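\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\VV}{\mathbb V}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Gr}{\mathcal Gr}
\newcommand{\p}{\mathfrak p}
\newcommand{\bv}{\mathbf v}
\newcommand{\ulam}{{\underline\lambda}}
\newcommand{\tk}{\widetilde\kappa}
\newcommand{\Tilt}{\cO_q^{tilt}(\tfrac GG)\text{-mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}[Theorem]{Conjecture}
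\numberwithin{equation}{section}

\begin{document}
\setcounter{tocdepth}{1}
\title{Quantum K-theoretic geometric Satake: all types, over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cautis and Kamnitzer conjectured that the equivariant K-theory of convolution varieties in the affine Grassmannian describes equivariant modules over the quantum function algebra $\cO_q(G)$. They proved this for $SL_n$, with $q$ generic or $q=1$.

We prove the conjecture for all simply-laced groups and show that it fails in types $B$ and $C$. It becomes true in every type if one uses a twisted affine Grassmannian. Our equivalence is monoidal, includes all tilting modules rather than only products of minuscule ones, and holds over $\Z[q^{\pm1/N}]$. It therefore specializes to every root of unity and every characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

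\subsection{The K-theoretic Satake conjecture}
Let $G$ be a simply-connected semisimple complex group and $Gr$ the affine Grassmannian of $G^\vee$. Spherical perverse sheaves on $Gr$ are representations of $G$ \cite{MV}, and the equivariant derived category is described by Harish-Chandra bimodules \cite{BF}. Cautis and Kamnitzer \cite{CK} proposed a multiplicative version of the second statement.

A sequence $\ulam$ of minuscule weights gives a smooth convolution variety $Gr^\ulam\to Gr$ and a tensor product $V(\ulam)$ of representations. The varieties are the objects of a category $KConv(Gr)$, whose morphisms are equivariant K-classes on fibre products. The equivariant modules $\cO_q(G)\otimes V(\ulam)$ form a category $\cO_q^{min}(\frac GG)$-mod. Write $\widetilde{G^\vee}$ for the simply-connected cover of $G^\vee$. The invariant form embeds the representation ring $E$ of $G$ in the representation ring $E^\vee$ of $\widetilde{G^\vee}$.

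\begin{Conjecture}[{\cite[Conjecture 3.4]{CK}}]\label{conj}
There are $E^\vee$-linear equivalences
\begin{align*}
\cO^{min}(\tfrac GG)\text{-mod}\otimes_EE^\vee&\cong KConv^{\widetilde{G^\vee}}(Gr),\\
\cO_q^{min}(\tfrac GG)\text{-mod}\otimes_EE^\vee&\cong KConv^{\widetilde{G^\vee}\times\C^\times}(Gr)\otimes\C(q),
\end{align*}
which match the tautological automorphisms $X_j$ with the determinant line bundles $\cL_j$.
\end{Conjecture}

The main theorem of \cite{CK} is the case $G=SL_n$. Its proof uses webs and skew Howe duality. As far as we know, the conjecture has remained open in the other types.

\subsection{The equivalence in all types}
Let $A=\Z[v^{\pm1}]$, where $v=q^{1/N}$ and $N=|Z(G)|^2$. A root of $q$ is already needed to define the $X_j$ (compare \cite[Remark 4.8]{CK}). We always adjoin $v$, also when we discuss Conjecture \ref{conj}.

Let $\Tilt$ be the category of equivariant modules $\cO_q(G)\otimes V$, where $V$ is a tilting module for Lusztig's quantum group over $A$. In section \ref{s:geo} we attach to $G$ an affine Grassmannian $\Gr$. It is $Gr$ when $G$ is simply-laced, and the Grassmannian of a twisted loop group otherwise. We also define a convolution category $\mathbf{KConv}(\Gr)$ over $A$. Its objects include the varieties $\Gr^\ulam$ and equivariant Bott--Samelson varieties over all spherical Schubert varieties.

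\begin{Theorem}\label{main}
For every simply-connected semisimple $G$ there is a monoidal equivalence
\[
\mathrm{Kar}\bigl(\Tilt\bigr)\cong\mathrm{Kar}\bigl(\mathbf{KConv}(\Gr)\bigr),
\]
linear over the representation ring of $G\times\Gm$. Here $\mathrm{Kar}$ adjoins finite sums and summands. For minuscule $\ulam$, the equivalence takes $\cO_q(G)\otimes V(\ulam)$ to $\Gr^\ulam$ and $X_j$ to $\cL_j$. It specializes to any commutative $A$-algebra.
\end{Theorem}

Over $\C(v)$, and over $\C$ with $v=1$, all representations are tilting. So the theorem describes all free equivariant modules, including those for $E_8$, $F_4$ and $G_2$, which have no minuscule weights. It also decides the conjecture.

\begin{Theorem}\label{decide}
Conjecture \ref{conj} holds for every simply-laced $G$. Both of its equivalences fail in types $B_n$ and $C_n$, for all $n\ge2$.
\end{Theorem}

In types $F_4$ and $G_2$ the conjecture concerns only the unit object.

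\subsection{The proof}
We construct fully faithful monoidal functors
\[
\Tilt\xrightarrow{\ \kappa\ }E\text{-bimodules}\xleftarrow{\ K\ }\mathbf{KConv}(\Gr).
\]
The functor $K$ is equivariant K-theory, and $\kappa$ is an explicit Whittaker reduction. Section \ref{s:bim} gives a criterion for two families of bimodules to have the same summands.

The main step in checking this criterion is Theorem \ref{ext}. It says that every invariant element of a costalk of $\kappa(V)$ comes from a morphism out of a Weyl module. We prove it by comparing leading terms. Canonical bases show that the leading terms of morphisms form a saturated lattice, and Frobenius splitting shows at $q=1$ that this lattice has full rank.

\subsection{Relationship to other work}

\subsubsection{Soergel bimodules}
Eberhardt \cite{Eb} studied K-theoretic Soergel bimodules and proved the full faithfulness in Proposition \ref{geo} for Bott--Samelson varieties of finite flag varieties. He also restated Conjecture \ref{conj} in terms of K-motives; we treat the additive categories only. A conjectural bimodule form of the equivalence is discussed in \cite{El}. In type $A$, Elias and Thomas \cite{ET} prove a related degree zero equivalence for generic $q$, and Dumanski and Krylov \cite{DK} reprove parts of \cite{CK} geometrically. L\"owit \cite{Lo} computes the equivariant K-theory ring of $Gr$.

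\subsubsection{Harish-Chandra bimodules}
Comparing the two sides by Whittaker reduction is the method of \cite{BF}. The twisted Whittaker characters are due to Sevostyanov \cite{Se}, and their use for this problem is suggested in \cite[\S2.6]{CK}. Vu \cite{Vu} identifies the completed principal block of quantum Harish-Chandra bimodules, at suitable odd complex roots of unity, with complexes of affine Soergel bimodules. Our equivalence involves no completion and no condition on $q$.

\subsubsection{Tilting modules and costalks}
The cohomological counterpart of our statement on tilting modules is due to Mautner and Riche \cite{MR}, in good characteristic. The link between costalks and intertwiners of Verma modules comes from \cite{GR}. For generic $q$, the case $\lambda=0$ of Theorem \ref{ext} is close to the Chevalley restriction theorem of \cite{Ba}. Lemma \ref{lift} adapts an argument for sheaves on moment graphs \cite{BM,Fi}.

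\section{Representation categories}

\subsection{Notation}
Fix $T\subset B\subset G$, with weight lattice $\Lambda$, dominant weights $\Lambda_+$, roots $\Phi$, simple roots $\alpha_1,\dots,\alpha_r$, fundamental weights $\omega_i$ and Weyl group $W$. Normalize $(\ ,\ )$ so that short roots have square length $2$. Put $d_\alpha=(\alpha,\alpha)/2$, $q_\alpha=q^{d_\alpha}$, $q_i=q_{\alpha_i}$ and $\lambda^*=-w_0\lambda$. Let $W_\lambda$ be the stabilizer of $\lambda$.

From now on
\[
\KK=\mathbb Q(v),\quad R=A[\Lambda],\quad Q=\mathrm{Frac}\,R,\quad E=R^W,\quad R_\lambda=R^{W_\lambda}.
\]
The ring $R$ is free over $E$ and over each $R_\lambda$ \cite{St}. We write $\doteq$ for equality up to a unit of $R$. For $\nu\in\Lambda$ define an automorphism $\tau_\nu$ and a unit $\xi_\nu$ of $R$ by
\[
\tau_\nu(e^\eta)=q^{-2(\nu,\eta)}e^\eta,\qquad \xi_\nu=q^{-(\nu,\nu)}e^\nu .
\]

\subsection{The quantum group}\label{s:qg}
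Let $U$ be Lusztig's form of $U_q\mathfrak g$ over $A$ and $\dot U$ its idempotented version. The coproduct is
\[
E_i\mapsto E_i\otimes1+K_i\otimes E_i,\qquad F_i\mapsto F_i\otimes K_i^{-1}+1\otimes F_i.
\]
A \emph{representation} is an integrable weight module, free of finite rank over $A$. On vectors of weights $\nu,\nu'$ the braiding is $\beta(a\otimes a')=q^{-(\nu,\nu')}\Theta(a'\otimes a)$, where $\Theta\in U^-\widehat\otimes U^+$ is the quasi-$R$-matrix \cite[Chapters 4 and 32]{Lu}.

Let $\Delta(\lambda)$ be the Weyl module, with extremal vectors $\bv_\eta$ for $\eta\in W\lambda$, and let $\nabla(\lambda)=\Delta(\lambda^*)^*$. A filtration by $\nabla$'s is called good. A representation is \emph{tilting} if it has both a Weyl filtration and a good filtration. We use the following standard facts.
\begin{enumerate}
\item If $V$ has a Weyl filtration and $V'$ a good one, then $\Ext^1(V,V')=0$, and $\Hom_U(V,V')$ is free and commutes with base change.
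\item Based modules have Weyl filtrations, and their tensor products are based \cite[Chapter 27]{Lu}. So tensor products preserve each kind of filtration.
\item Every $\lambda\in\Lambda_+$ is the highest weight of a tilting module \cite[Proposition 4.26]{Ro}. Minuscule Weyl modules are tilting.
\item The matrix coefficients of representations whose weights have length at most $c$ filter $\cO_q(G)$, with layers $\bigoplus_{|\mu|=c}\nabla(\mu)\otimes\Delta(\mu)^*$ \cite[Chapter 29]{Lu}.
\end{enumerate}

\subsection{Horizontal trace}
The morphisms from $\cO_q(G)\otimes V$ to $\cO_q(G)\otimes V'$ are
\[
\cH(V,V')=\Hom_U(V,\cO_q(G)\otimes V').
\]
Over $\KK$ they are the morphisms of the horizontal trace \cite[Proposition 2.6]{CK}. These are sums of classes $[Z,\phi]$, where $\phi:V\otimes Z\to Z\otimes V'$ is $U$-linear. For $u\in\dot U$ put
\[
\phi\langle u\rangle a=\sum_z(z^*u\otimes1)\,\phi(a\otimes z),
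\]
where $z$ and $z^*$ run over dual bases. The identification in \cite{CK} uses one braiding, which is invertible over $A$. Hence a morphism over $\KK$ lies in $\cH(V,V')$ exactly when all $\phi\langle u\rangle$ map $V$ into $V'$.

Suppose that $V$ has a Weyl filtration and $V'$ a good one. By facts (1), (2) and (4), $\cH(V,V')$ commutes with base change and has a filtration with
\begin{equation}\label{PW}
\cH_{\le c}/\cH_{<c}=\bigoplus_{\mu\in\Lambda_+,\ |\mu|=c}\Hom_U\bigl(\Delta(\mu^*)\otimes V\otimes\Delta(\mu),V'\bigr).
\end{equation}
Let $\phi\in\cH_{\le c}$ have leading term $(\Psi_\mu)$. Then $\phi\langle1_\eta\rangle=0$ for $|\eta|>c$. For $\eta\in W\mu$, with $\bv_{-\eta}$ dual to $\bv_\eta$, we have
\begin{equation}\label{lead}
\phi\langle1_\eta\rangle a=\Psi_\mu(\bv_{-\eta}\otimes a\otimes\bv_\eta).
\end{equation}

Let $M$ be a module over $\KK$ in category $\cO$, with weights in $\Lambda$. Wrapping an annular diagram around a strand labelled $M$ gives a map $\phi_M:M\otimes V\to M\otimes V'$. Explicitly, $\phi_M$ is the partial trace over $Z$, taken with $K_{2\rho}^{-1}$, of
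\begin{equation}\label{act}
\beta_{Z,M\otimes V'}\circ(\beta_{M,Z}\otimes1)\circ(1\otimes\phi).
\end{equation}
It is natural in $M$ and respects composition. We orient the crossings in the monoidal structure of \cite[\S2.4]{CK} so that
\[
(\phi\otimes1)_M=\phi_M\otimes1,\qquad(1_V\otimes\phi)_M=\phi_{M\otimes V}.
\]
The opposite choice amounts to $q\mapsto q^{-1}$.

The character $z\in E$ of a representation $Z$ gives the endomorphism $[Z,1]$ of the unit object, and $z\otimes1_V$ is the $E$-linear structure. The tautological automorphism of the identity functor is $X_V=[V,1_{V\otimes V}]$; see the proof of \cite[Proposition 4.7]{CK}. Placing it on the $j$th tensor factor gives $X_j$.

\section{Geometry of affine Grassmannians}\label{s:geo}

\subsection{The twisted Grassmannian}
We describe $\Gr$ for simple $G$; in general one takes a product. Let $H$ be the adjoint simply-laced group with a pinned automorphism $\sigma$ such that $H^\sigma=G_{ad}$. Thus $\sigma=1$ if $G$ is simply-laced. For $G$ of type $B_n,C_n,F_4,G_2$, the group $H$ has type $D_{n+1},A_{2n-1},E_6,D_4$ respectively. Let $\sigma$ multiply the variable $u$ by a root of unity of the same order, and put
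\[
L=H(\C((u)))^\sigma,\qquad L^+=H(\C[[u]])^\sigma,\qquad\Gr=L/L^+.
\]
The group $G$ acts through $G_{ad}$. We let a copy of $\Gm$ with basic character $v$ scale $u$ by $e^\delta=q^{-2}$. Then $\widehat T=T\times\Gm$ has representation ring $R$, and $G\times\Gm$ has representation ring $E$.

The real affine roots are $\alpha+kd_\alpha\delta$, for $\alpha\in\Phi$ and $k\in\Z$. The following facts are standard \cite{PR,Ku}.
\begin{enumerate}
\item[(G1)] The $\widehat T$-fixed points are the $u^\nu$ with $\nu\in\Lambda$, and the components are indexed by $\Lambda/\Z\Phi$. For minuscule $\lambda$, the orbit $\Gr^\lambda=L^+u^\lambda$ is a partial flag variety of $G$, whose Levi has Weyl group $W_\lambda$.
\item[(G2)] The Iwahori orbit $O_\nu$ of $u^\nu$ is an affine space, and the orbit map has a $\widehat T$-equivariant section. The weights of $O_\nu$ are $\alpha+kd_\alpha\delta$ for $0\le k<\langle\nu,\alpha^\vee\rangle$ and $-\alpha+kd_\alpha\delta$ for $0<k<-\langle\nu,\alpha^\vee\rangle$, where $\alpha>0$.
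\item[(G3)] A representation of $G$ with character $z$ gives a tautological bundle whose fibre at $u^\nu$ has character $\tau_\nu(z)$. The basic ample line bundle $\cL$ has fibre $\xi_\nu$ at $u^\nu$.
\end{enumerate}

\subsection{The category $\mathbf{KConv}(\Gr)$}
An object is a smooth projective $L^+\rtimes\Gm$-variety $Y$ with finitely many $\widehat T$-fixed points, together with an equivariant map $p:Y\to\Gr$. We set
\[
\Hom(Y,Y')=K^{G\times\Gm}(Y\times_{\Gr}Y'),
\]
with integral coefficients, and compose by convolution \cite[\S5.2]{CG}.

The objects are closed under the twisted product $Y\widetilde\times Y'$. They include $\Gr^\ulam=\Gr^{\lambda_1}\widetilde\times\cdots\widetilde\times\Gr^{\lambda_m}$ for minuscule $\ulam$. As in \cite{CK}, this variety carries the line bundles $\cL_j=p_j^*\cL\otimes p_{j-1}^*\cL^{-1}$, where $p_j$ records the $j$th point of a chain. For any $\lambda\in\Lambda_+$, inducing a Bott--Samelson resolution from the Iwahori subgroup to $L^+$ gives an object with image $\overline{\Gr^\lambda}$.

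\section{Bimodules}\label{s:bim}

\subsection{Admissible bimodules}
Let $M$ be an $E$-bimodule over $A$ that is finitely generated and projective on the left. Put $\widetilde M=R\otimes_EM$ and $M_Q=Q\otimes_EM$. An element $m\in M_Q$ has \emph{degree} $\nu$ if $mz=\tau_\nu(z)m$ for all $z\in E$. We call $M$ \emph{admissible} if:
\begin{itemize}
\item $M_Q$ is the direct sum of its homogeneous parts;
\item $\widetilde M$ is stable under the operator $\Xi$ that acts by $\xi_\nu$ in degree $\nu$;
\item $\widetilde M$ is stable under the projections onto cosets of $\Z\Phi$.
\end{itemize}
The group $W$ permutes the degrees. The graded $R$-linear maps $\widetilde M\to\widetilde M'$ form the module $R\otimes_E\Hom(M,M')$. The left dual $M^\vee=\Hom_E(M,E)$, with right action induced from that on $M$, is admissible and has the same degrees.

Fix an injective homomorphism $h:\Lambda\to\mathbb R$ that is positive on positive roots. Order $\Lambda$ first by $|\nu|$ and then by $h(\nu)$, and call this order $\prec$. The top element of a finite $W$-stable set is dominant.

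For $\Sigma\subset\Lambda$, let $M_\Sigma$ be the set of elements of $\widetilde M$ supported in $\Sigma$, and let $M^\Sigma$ be the projection of $\widetilde M$ to the degrees in $\Sigma$. Let $M^{[\nu]}$ be the projection of $M_{\preceq\nu}$ to degree $\nu$. Thus $M_\nu\subset M^{[\nu]}\subset M^\nu$. The \emph{costalk} $M_\nu$ is reflexive, and $(M^\vee)_\nu=(M^\nu)^*$.

\subsection{Codimension one}
If $\nu\ne\nu'$ and $\nu'-\nu\in\Z\alpha$ for a positive root $\alpha$, put
\[
\ell_{\nu\nu'}=1-q^{-(\nu+\nu',\alpha)}e^\alpha .
\]
Let $p_\nu$ be the product of these elements over all such $\nu'\prec\nu$. For a height one prime $\p\subset R$, call $\nu$ and $\nu'$ \emph{partners} if $\ell_{\nu\nu'}\in\p$. A weight has at most one partner. A \emph{block} is a pair of partners or a weight without a partner.

\begin{Lemma}\label{block}
If $M$ is admissible, then $\widetilde M_\p$ is the direct sum of its parts supported on blocks, and $\p M^\nu_\p\subset\widetilde M_\p$ for all $\nu$.
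\end{Lemma}

\begin{proof}
We may work in one coset of $\Z\Phi$. The right action of $E$ and the operator $\Xi$ generate a commutative $R_\p$-algebra, with one character for each degree. The module $\widetilde M_\p$ splits according to the reductions of these characters modulo $\p$.

Suppose that the reductions agree for $\nu\ne\nu'$. Then $\xi_\nu-\xi_{\nu'}\in\p$, so $\p\cap A=0$ and $\p$ is a divisor in $T_\KK$. Let $t$ be its generic point, and let $q^{-2\nu}\in T(\KK)$ be the point $e^\eta\mapsto q^{-2(\nu,\eta)}$. Then $tq^{-2\nu'}=w(tq^{-2\nu})$ for some $w\in W$. We have $w\ne1$ because $q$ is transcendental. The equation holds along a divisor, so $w$ is a reflection $s_\alpha$.

Evaluating characters orthogonal to $\alpha$ gives $\nu'-\nu=k\alpha$, and $k\in\Z$ because we are in one coset. Evaluating a character $\eta$ with $\langle\eta,\alpha^\vee\rangle=1$ gives $\ell_{\nu\nu'}\in\p$. This proves the first claim. Since $\xi_{\nu'}/\xi_\nu=(1-\ell_{\nu\nu'})^k$, the difference $\xi_\nu-\xi_{\nu'}$ generates $\p R_\p$. Applying $\Xi-\xi_{\nu'}$ to the block proves the second claim.
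\end{proof}

So a block $\{\nu'\prec\nu\}$ is a direct sum of rank one lattices and copies of
\[
P_{\nu\nu'}=\{(a,a')\in R_\p^2:a\equiv a'\bmod\p\}.
\]
We call $M$ \emph{balanced} if no block has a rank one summand in its larger degree $\nu$. Equivalently, $(M_\nu)_\p=\p M^\nu_\p$ for every such block. This condition is preserved by duality.

We call $M$ \emph{flabby} if every $M^{[\nu]}$ is reflexive. Then every $M^{\succeq\nu}$ is reflexive, being an iterated extension of these modules. If $M$ is balanced and flabby, then
\begin{equation}\label{euler}
M_\nu=p_\nu M^{[\nu]},
\end{equation}
since both sides are reflexive and they agree at each $\p$.

Finally, $M$ is \emph{pure} if it is balanced, $M$ and $M^\vee$ are flabby, and all $M^\nu$ and $(M^\vee)^\nu$ are projective. Sums and summands of pure bimodules are pure.

\subsection{A recognition principle}

\begin{Proposition}\label{recog}
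Let $\cS$ be a family of pure bimodules in which every dominant weight is the top degree of some member. Let $X$ be balanced, with $X$ and $X^\vee$ flabby. Assume that for each $\lambda\in\Lambda_+$ there is a set $\Sigma\ni\lambda$, whose other elements are longer than $\lambda$, such that $X_\Sigma$ is projective. Then $X$ is a summand of a finite sum of members of $\cS$.
\end{Proposition}

A pure $X$ satisfies the last hypothesis with $\Sigma=\{\lambda\}$.

\begin{Lemma}\label{lift}
Let $S$ be pure with top degree $\lambda$, and let $X$ be flabby. Every $R$-linear map $S^\lambda\to X^{[\lambda]}$ is the degree $\lambda$ part of a graded map $\widetilde S\to\widetilde X$.
\end{Lemma}

\begin{proof}
We construct graded maps $f:S^{\succeq\mu}\to X^{\succeq\mu}$ by descending induction, starting at $\mu=\lambda$. Suppose that $f$ is defined in degrees $\succ\mu$. As $S^\mu$ is projective, $S^{\succeq\mu}\cong C\oplus S^\mu$, where $C$ consists of the elements whose degree $\mu$ part is zero.

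We claim that $f(C)$, extended by zero in degree $\mu$, lies in $X^{\succeq\mu}$. By reflexivity we can check this at each $\p$, block by block. The only case to consider is a block $\{\mu\prec\mu'\}$. There $C$ is $\p S^{\mu'}$, since $S$ is balanced. It maps into $\p X^{\mu'}$, which lies in $\widetilde X_\p$ by Lemma \ref{block}.

This defines $f$ on $C$. On the projective complement, choose any lift along $X^{\succeq\mu}\to X^{\succ\mu}$. The resulting map lifts the previous one and sends $C$ into degrees $\succ\mu$, so it is graded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{recog}]
Let $S\in\cS$ have top degree $\lambda$. By \eqref{euler},
\[
(S^\vee)^\lambda=p_\lambda^{-1}(S^\lambda)^*,\qquad (X^\vee)^{[\lambda]}=p_\lambda^{-1}(X^\lambda)^*.
\]
So Lemma \ref{lift}, applied to the duals, shows that every map $X^\lambda\to S^\lambda$ also extends to a graded map. Both extension statements survive flat base change and passage to summands of $X$.

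Let $\mathcal J\subset\End X$ be the ideal of maps that factor through sums of members of $\cS$. Suppose that it is proper. Complete the left action of $E$ at a maximal ideal $\mathfrak m$ where it remains proper. The completion of $X$ is a sum of bimodules with local endomorphism rings. For one of them, $X'$, the identity is not in the completion of $\mathcal J$. Every endomorphism of $X'$ that factors through $\cS$ then lies in the radical $\mathfrak r$ of $\End X'$.

Let $\lambda$ be the top degree of $X'$. The module $P=X'^\lambda=X'^{[\lambda]}$ is nonzero. It is projective, because $p_\lambda P=X'_\lambda=X'_\Sigma$. So its identity factors through a sum of copies of the completion of $S^\lambda$. Extending the two factors gives an element of $R\otimes_E\mathfrak r$ that acts as the identity on $P$. But this ideal is nilpotent modulo $\mathfrak m$. Hence $P=\mathfrak mP$, which contradicts Nakayama's lemma.
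\end{proof}

\section{From KConv to bimodules}

Let $K(Y)=K^{G\times\Gm}(Y)$, with the right action of $E$ given by the tautological bundles. Since $G$ is simply connected, $K^{\widehat T}=R\otimes_EK^{G\times\Gm}$ \cite[Theorem 6.1.22]{CG}.

\begin{Proposition}\label{geo}
Each $K(Y)$ is pure, the functor $K$ is fully faithful, and $K(Y\widetilde\times Y')\cong K(Y)\otimes_EK(Y')$.
\end{Proposition}

We give $\mathbf{KConv}(\Gr)$ the resulting monoidal structure.

\begin{proof}
Call a $\widehat T$-variety \emph{paved} if it is filtered by closed invariant subsets whose differences are affine spaces with linear action. Its equivariant K-group is then free over $R$, on the classes of the cell closures \cite[\S5.5]{CG}.

Each generic cocharacter of $\widehat T$ gives a Bia\l ynicki-Birula paving of $Y$. The bases for opposite cocharacters pair unitriangularly under $\chi(a\otimes b)$. Hence $M=K(Y)$ is self-dual, and
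\begin{equation}\label{kun}
K^{\widehat T}(Y\times Y')=\Hom_R\bigl(K^{\widehat T}(Y),K^{\widehat T}(Y')\bigr).
\end{equation}
By localization and (G3), $M$ is admissible. Its degree $\nu$ part is spanned by the fixed points of $Y_\nu=p^{-1}(u^\nu)$, and $\Xi$ is multiplication by $p^*\cL$.

First choose the cocharacter in the fundamental alcove. Its attracting sets in $\Gr$ are the $O_\nu$, whose closure order is refined by $\prec$. So each $p^{-1}(O_\nu)\cong O_\nu\times Y_\nu$ is a union of cells, and $M^{[\nu]}=K^{\widehat T}(p^{-1}(O_\nu))$ is free.

Next conjugate this cocharacter by $u^\nu$. The attracting set of $u^\nu$ is now a point, so $Y_\nu$ and its complement are both paved. Hence $M_\nu=K^{\widehat T}(Y_\nu)$ is a direct summand of $\widetilde M$. By self-duality, $M^\nu$ is projective. By (G2), the Euler class of $O_\nu$ is $p_\nu$ up to a unit. So $M_\nu=p_\nu M^{[\nu]}$, and $M$ is balanced. This proves purity.

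Let $Z=Y\times_{\Gr}Y'$, and let $C\subset p^{-1}(O_\nu)$ be a cell of the first paving. The section in (G2) gives an equivariant automorphism of $C\times Y'$ that carries $Z\cap(C\times Y')$ to $C\times Y'_\nu$. So $Z$ and its complement in $Y\times Y'$ are paved. Therefore $K^{\widehat T}(Z)$ embeds in $K^{\widehat T}(Y\times Y')$ as the classes whose restriction to the complement is torsion. By localization, these correspond under \eqref{kun} to the graded maps. Full faithfulness follows by descent from $R$ to $E$.

Finally, the twisted external product gives a map $K(Y)\otimes_EK(Y')\to K(Y\widetilde\times Y')$. Over each cell $C$ as above, the fibration is trivial, with fibre $Y'$ and torus action twisted by $\tau_\nu$. So after tensoring with $R$, the map is an isomorphism on each layer of the cell filtration.
\end{proof}

Regard $R_\lambda$ as a bimodule through the inclusion of $E$ on the left and through $\tau_\lambda$ on the right. For minuscule $\lambda$, restriction to $u^\lambda$ gives $K(\Gr^\lambda)\cong R_\lambda$.

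\section{From $\cO_q(G)$-modules to bimodules}

\subsection{Whittaker coinvariants}
Define a bilinear form by $\varepsilon(\alpha_i,\alpha_j)=(\alpha_i,\alpha_j)$ for $i>j$, and $\varepsilon(\alpha_i,\alpha_j)=0$ for $i\le j$. On $\Lambda$ it takes values in $\frac1N\Z$. The weights $\gamma_i=\omega_i+\sum_{j<i}\langle\alpha_i,\alpha_j^\vee\rangle\omega_j$ satisfy
\begin{equation}\label{gam}
(\mu,\alpha_i)-\varepsilon(\mu,\alpha_i)+\varepsilon(\alpha_i,\mu)=2(\mu,\gamma_i).
\end{equation}
For $\zeta=\sum n_i\alpha_i$ with $n_i\ge0$, put $\gamma(\zeta)=\sum n_i\gamma_i$ and $E^{(\zeta)}=E_1^{(n_1)}\cdots E_r^{(n_r)}$.

Let $m\in M$ and $a\in V$ have weights $\mu$ and $\nu$. Set
\begin{gather*}
f_im=(q_i^{-1}-q_i)\,q^{\varepsilon(\alpha_i,\mu)}F_im,\qquad m\odot a=q^{(\mu,\nu)-\varepsilon(\mu,\nu)}m\otimes a,\\
\VV(M)=M\Big/\sum_i(f_i-1)M.
\end{gather*}
From the coproduct and \eqref{gam} we get
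\begin{equation}\label{cop}
f_i(m\odot a)=f_im\odot a+q^{2(\mu,\gamma_i)}\,m\odot f_ia.
\end{equation}

For a word $y=F_{i_1}\cdots F_{i_k}$ of weight $-\zeta$, we have $[ym]=q^{-\varepsilon(\zeta,\mu)}\psi(y)[m]$ in $\VV(M)$, where
\[
\psi(y)=\prod_j(q_{i_j}^{-1}-q_{i_j})^{-1}\prod_{j<l,\ i_j>i_l}q^{(\alpha_{i_j},\alpha_{i_l})}.
\]
Up to a factor depending only on $\zeta$, this is the pairing of $y$ with $E^{(\zeta)}$ under Lusztig's form. So $\psi$ is well defined on $U^-_\KK$. The expression of $\Theta$ in dual bases \cite[4.1.2]{Lu} gives
\begin{equation}\label{theta}
(\psi\otimes1)\Theta=\sum_\zeta\prod_iq_i^{-n_i(n_i-1)/2}\,E^{(\zeta)}.
\end{equation}
If $M$ is free over $U^-_\KK$ on some weight vectors, their classes form a basis of $\VV(M)$. In particular, $\VV$ is exact on modules with Verma flags.

Let $M(x)$ be the Verma module with highest weight vector $\bv_x$, for $x\in\Lambda$. We identify $V_\KK$ with $\VV(M(x)\otimes V)$ by $a\mapsto[\bv_x\odot a]$. We regard $R$ as a ring of functions of $x$, by $e^\eta(x)=q^{-2(x+\rho,\eta)}$. Thus an element of
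\[
\tk(V)=R\otimes_AV
\]
has a value in each $\VV(M(x)\otimes V)$. Identities can be checked on any Zariski dense set of $x$, such as the dominant weights.

\begin{Lemma}
For $\phi\in\cH(V,V')$, the maps $\VV(\phi_{M(x)})$ are the values of an $R$-linear map $\tk(\phi):\tk(V)\to\tk(V')$. For $a\in V_\nu$,
\begin{equation}\label{form}
\tk(\phi)a=\sum_\eta q^{-(\eta,\nu)}e^\eta\phi\langle1_\eta\rangle a+\sum_{\eta,\ \zeta\ne0}v^{*}e^{\eta+\gamma(\zeta)}\phi\langle E^{(\zeta)}1_\eta\rangle a .
\end{equation}
Here and below, $v^*$ stands for an integer power of $v$ independent of $x$.
\end{Lemma}

\begin{proof}
Apply \eqref{act} to $\bv_x\otimes a\otimes z$, and consider a term $z'\otimes a'$ of $\phi(a\otimes z)$, of weights $\eta$ and $\nu'$. The first braiding contributes only $q^{-(x,\eta)}$, since $\bv_x$ is a highest weight vector. The second gives $q^{-(\eta,x+\nu')}\Theta\bigl((\bv_x\otimes a')\otimes z'\bigr)$.

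In $\VV$, the $\zeta$-component of $\Theta$ can be replaced by $q^{-\varepsilon(\zeta,x+\nu')}$ times the corresponding term of \eqref{theta}. Taking the trace forces $\nu'=\nu+\zeta$ and contributes $q^{-2(\rho,\eta+\zeta)}$. Passing from $\otimes$ to $\odot$ contributes $q^{-(x,\zeta)+\varepsilon(x,\zeta)}$. By \eqref{gam}, the total dependence on $x$ is $q^{-2(x,\eta+\gamma(\zeta))}$.
\end{proof}

\subsection{The Weyl group action}
Suppose that $n=\langle x+\rho,\alpha_i^\vee\rangle>0$. Embed $M(s_i\cdot x)$ in $M(x)$ by $\bv_{s_i\cdot x}\mapsto f_i^n\bv_x$. By \eqref{cop}, the induced map $\VV(M(s_i\cdot x)\otimes V)\to\VV(M(x)\otimes V)$ is
\[
S_i(x)=\prod_{k=0}^{n-1}\bigl(1-q^{2(x,\gamma_i)}q_i^{-2k}f_i\bigr).
\]
Since $q_i^{-2n}=e^{\alpha_i}(x)$, the $q$-binomial theorem shows that this is the value of
\begin{equation}\label{Si}
S_i=\sum_{k\ge0}v^*e^{-k\gamma_i}\prod_{j=0}^{k-1}(1-q_i^{2j}e^{\alpha_i})\,F_i^{(k)}.
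\end{equation}
The term $k=0$ is the identity. Define $(s_iy)(x)=S_i(x)\,y(s_i\cdot x)$ for $y\in\tk(V)$.

\begin{Lemma}
This is a semilinear action of $W$ that commutes with all $\tk(\phi)$. The module $\kappa(V)=\tk(V)^W$ is finitely generated and projective over $E$, and $R\otimes_E\kappa(V)=\tk(V)$.
\end{Lemma}

\begin{proof}
Let $\mathbf e(z)\in1+z\KK[[z]]$ satisfy $\mathbf e(z)=(1-z)\mathbf e(q_i^{-2}z)$. Then
\[
S_i(x)=\mathbf e(q^{2(x,\gamma_i)}f_i)\,\mathbf e(q^{2(s_i\cdot x,\gamma_i)}f_i)^{-1},
\]
so $s_i^2=1$. For dominant $x$, the two sides of a braid relation give embeddings $M(w\cdot x)\to M(x)$. They are proportional by the quantum Verma identities \cite[\S39.3]{Lu}. Both send the class of the generator to $[\bv_x]$ in $\VV$, so they are equal. The action commutes with $\tk(\phi)$ because $\phi_M$ is natural in $M$.

By \eqref{Si}, $s_i$ is congruent to the identity modulo $1-e^{\alpha_i}$. So the Demazure operators preserve $\tk(V)$. For simply-connected $G$, these operators and $R$ generate $\End_E(R)$ \cite{HLS}. The last two claims follow by Morita equivalence.
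\end{proof}

We write $\kappa(\phi)$ for the restriction of $\tk(\phi)$. Let $z\in E$ act on the right of $\kappa(V)$ by $\kappa(1_V\otimes z)$, that is, by the central element $z$ acting on $M(x)\otimes V$. This makes $\kappa$ an $E$-linear functor to bimodules.

\subsection{The grading}
By \eqref{form}, $\tk(X_V)$ acts on $V_\nu$ by $\xi_\nu$ plus terms of higher weight. The $\xi_\nu$ are distinct. So there is a unique operator $J$ on $Q\otimes V$, equal to $1$ plus terms that raise weights, such that $J(Q\otimes V_\nu)$ is the $\xi_\nu$-eigenspace. The denominators of $J$ are products of differences $\xi_\nu-\xi_{\nu'}$.

The right action of $z$ commutes with $\tk(X_V)$, and is $\tau_\nu(z)$ on the Verma subquotients $M(x+\nu)$. Hence $J(Q\otimes V_\nu)$ is the degree $\nu$ part. So $\kappa(V)$ is admissible, with $\Xi=\tk(X_V)$. Moreover,
\begin{equation}\label{half}
\kappa(V)_\Sigma=R\otimes\bigoplus_{\nu\in\Sigma}V_\nu\quad\text{for }\Sigma=\{\nu:(\nu,\lambda)\ge(\lambda,\lambda)\},\ \lambda\in\Lambda_+ .
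\end{equation}

\begin{Lemma}\label{bal}
The bimodule $\kappa(V)$ is balanced.
\end{Lemma}

\begin{proof}
Let $\nu,\nu'$ be partners at $\p$ with $|\nu'|\le|\nu|$. We show that their block has no rank one summand of degree $\nu$. This statement is $W$-invariant, so we may assume that $\nu'-\nu\in\Z\alpha_i$. We may work over $\KK$, since $\p\cap A=0$.

Let $V^{\circ}$ be the sum of the weight spaces in $\nu+\Z\alpha_i$. Then $R\otimes V^\circ$ is a $\Xi$-stable subquotient of $\tk(V)$, and by Lemma \ref{block} it has the same block at $\{\nu,\nu'\}$. On it, $\Xi$ acts by the terms of \eqref{form} with $\zeta\in\Z\alpha_i$. These terms are the result of the same construction for the Levi subalgebra generated by $E_i$, $F_i$ and the torus. So we may replace $U$ by this subalgebra and take $V^\circ$ irreducible.

The Casimir element $(q_i-q_i^{-1})^2F_iE_i+q_iK_i+q_i^{-1}K_i^{-1}$ now acts, and it commutes with $\Xi$. Multiplied by $q^{-(x+\rho,\alpha_i)}$, it sends $a\in V^\circ_\mu$ to
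\[
c_\mu a+k_\mu e^{\gamma_i}E_ia,\qquad c_\mu=q^{(\mu,\alpha_i)}+q^{-(\mu,\alpha_i)}e^{\alpha_i},\quad k_\mu\in\KK^\times .
\]
This bidiagonal operator $C$ has the lowest weight vector as a cyclic vector. So the lattice is $R_\KK[C]/\prod_\mu(C-c_\mu)$. Since $c_\mu-c_{\mu'}\in\KK^\times\ell_{\mu\mu'}$, the block is $P_{\nu\nu'}$ whenever both weights occur. If $\nu$ occurs in $V^\circ$, then so does $\nu'$.
\end{proof}

\section{An extension theorem}

Fix $\lambda\in\Lambda_+$ and a representation $V$ with a good filtration. Let $\cY=\cY_\lambda(V)$ be the module of $W_\lambda$-invariants in the costalk $\kappa(V)_\lambda$. The vector $\bv_\lambda\in\tk(\Delta(\lambda))$ has degree $\lambda$, and it is $W_\lambda$-invariant by \eqref{Si}.

\begin{Theorem}\label{ext}
The map $\cH(\Delta(\lambda),V)\to\cY$, $\phi\mapsto\tk(\phi)\bv_\lambda$, is surjective. For $\lambda=0$ it is bijective.
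\end{Theorem}

\subsection{Leading terms}
Each $y\in\cY$ equals $Jf$, where $f=\sum_\eta e^\eta f_\eta\in R\otimes V_\lambda$ is its weight $\lambda$ component. Let $\cY_{\le c}$ consist of the $y$ with $f_\eta=0$ for $|\eta|>c$. The leading term $(q^{(\eta,\lambda)}f_\eta)_{|\eta|=c}$ embeds $\cY_{\le c}/\cY_{<c}$ in $\bigoplus_{|\eta|=c}V_\lambda$.

For $\mu\in\Lambda_+$ and $\eta\in W\mu$, put
\[
\mathcal N_\mu=\Delta(\mu^*)\otimes\Delta(\lambda)\otimes\Delta(\mu),\qquad g_\eta=\bv_{-\eta}\otimes\bv_\lambda\otimes\bv_\eta .
\]
By \eqref{PW}, \eqref{lead} and \eqref{form}, $\cH_{\le c}$ maps into $\cY_{\le c}$. The leading terms of its image form the module
\[
L_c=\bigl\{(\Psi_\mu(g_\eta))_{|\eta|=c}\ :\ \Psi_\mu\in\Hom_U(\mathcal N_\mu,V)\bigr\}.
\]
Let $\bar L_c$ be the space defined in the same way for the complex group $G$.

\begin{Proposition}\label{sat}
The submodule $L_c\subset\bigoplus_{|\eta|=c}V_\lambda$ is saturated over $A$, and $\rk L_c=\dim\bar L_c$.
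\end{Proposition}

\begin{Proposition}\label{count}
We have $\rk_A\cY_{\le c}\le\sum_{c'\le c}\dim\bar L_{c'}$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{ext}]
The layer $\cY_{\le c}/\cY_{<c}$ contains $L_c$. By the two propositions, they have the same rank for every $c$. As $L_c$ is saturated, they are equal. Surjectivity follows by induction on $c$.

If $\lambda=0$, then $g_\mu$ generates $\mathcal N_\mu$. So a nonzero $\phi$ has a nonzero leading term.
\end{proof}

\subsection{Canonical bases}
Call a submodule over the base ring \emph{based} if it is spanned by part of the canonical basis. Let $U_i$ be the subalgebra generated by the torus and the divided powers of $E_i$ and $F_i$. The next lemma is due to Kashiwara \cite{Ka}; we include a proof of the integral form that we need.

\begin{Lemma}\label{kash}
Let $S$ be a based, $U^+$-stable submodule of a based module $M$. Then $U_iS$ and $US$ are based and $U^+$-stable.
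\end{Lemma}

\begin{proof}
Stability is clear, and $US$ is reached by applying the $U_i$ repeatedly. For $U_iS$ we forget the other generators, work over $\Z[q^{\pm1}]$, and induct on the rank of $M$.

Let $b$ be a basis vector of maximal $\alpha_i^\vee$-weight. Then $M'=U_ib$ is a based Weyl submodule and $M/M'$ is based \cite[\S27.1]{Lu}. By induction, the image of $U_iS$ in $M/M'$ is based. If $b\in S$, we are done.

Otherwise, let $\pi$ be the $U_i$-linear projection onto $M'$, over $\mathbb Q(q)$, that kills the other basis vectors of this weight. The space $\pi(S)$ is $E_i$-stable and has no top weight component, so it is zero. Let $b'\notin M'$ be a basis vector whose image lies in the image of $U_iS$. Then $b'-\pi(b')\in U_iS$, so $\pi(b')$ is integral. It is also bar-invariant. It vanishes at $q=\infty$, since $b'$ lies in another component of the crystal. Hence $\pi(b')=0$, and these $b'$ span $U_iS$.
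\end{proof}

\begin{proof}[Proof of Proposition \ref{sat}]
We claim that $\cM_\mu=\sum_{\eta\in W\mu}Ug_\eta$ is a based submodule of $\mathcal N_\mu$. (For two tensor factors, see \cite[Theorem 2.2]{BW}.) We use three observations.

(a) If $S$ is based and $U^+$-stable, then so is its tensor product on the right with a highest weight vector. Indeed, $\Theta$ fixes these tensors.

(b) Let $y$ be a tensor product of extremal vectors, all killed by $E_i$. Let $y'$ be the product of the reflected extremal vectors. Then $U_iy$ is a Weyl module for $U_i$ with lowest vector $y'$. So $U_iU^+y=U^+y'$.

(c) The vectors $\bv_{-\eta}\otimes\bv_\nu\otimes\bv_\eta$ and $\bv_{-s_i\eta}\otimes\bv_{s_i\nu}\otimes\bv_{s_i\eta}$ generate the same $U_i$-module. To see this, note that the middle factor and one of its neighbours are both highest or both lowest for $U_i$. Group them together. The two vectors are then the ``highest $\otimes$ lowest'' and ``lowest $\otimes$ highest'' vectors in a tensor product of two Weyl modules, and each of these generates it.

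By (c), each $Ug_\eta$ equals $U(\bv_{-\mu}\otimes\bv_{w\lambda}\otimes\bv_\mu)$ for some $w\in W$. Write $w_0=ww'$, so that lengths add. Start with $\bv_{\mu^*}$ and apply (b) along a reduced word for $w'$. Tensor with $\bv_\lambda$, apply (b) along a reduced word for $w$, and tensor with $\bv_\mu$. By (a) and Lemma \ref{kash}, the result $U^+(\bv_{-\mu}\otimes\bv_{w\lambda}\otimes\bv_\mu)$ is based. So is the $U$-module that it generates. This proves the claim.

Now $\cM_\mu$ and $\mathcal N_\mu/\cM_\mu$ have Weyl filtrations. So every map $\cM_\mu\to V$ extends to $\mathcal N_\mu$, and
\[
L_c=\bigoplus_{|\mu|=c}\Hom_U(\cM_\mu,V),
\]
compatibly with specialization to $v=1$. A map defined over $\KK$ is integral as soon as it is integral on the generators $g_\eta$. Thus $L_c$ is saturated.
\end{proof}

\subsection{The count at $q=1$}
In this subsection, groups and modules are over $\C$. Let $P\supset B$ be the stabilizer of the line $\C\bv_\lambda$, and put $V'=V\otimes\C_{-\lambda}$, a $P$-module. We use two known theorems.
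\begin{itemize}
\item (van der Kallen \cite[Theorem 1.6]{vK1}, \cite[Chapter 3]{vK2}.) A finite-dimensional $B$-module whose weights have length at most $c$ embeds in one that satisfies the same bound and is filtered by duals of Demazure modules.
\item (\cite[Theorem 2.3.10]{BK}.) In positive characteristic, $(G/B)^3$ has a Frobenius splitting compatible with all subvarieties defined by bounding the relative positions of $(x_1,x_2)$ and of $(x_2,x_3)$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{count}]
The denominators of $J$ are prime to $v-1$. So if $f\in R\otimes V_\lambda$ and $J(v-1)f\in\cY$, then $Jf\in\cY$. Hence the specializations at $v=1$ of the $f$'s from $\cY_{\le c}$ span a space of dimension $\rk\cY_{\le c}$. It is enough to show that each nonzero $f$ in this space has its leading term in some $\bar L_{c'}$.

\emph{Step 1: $f$ extends to a conjugation-equivariant regular map $\tilde f:P\to V'$.}
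At $v=1$, the operators $\Xi$ and $S_i$ become the group elements
\[
b(t)=\prod_{i=1}^r\exp(\gamma_i(t)E_i)\cdot t,\qquad S_i(t)=\exp\bigl(\gamma_i(t)^{-1}(1-\alpha_i(t))F_i\bigr).
\]
Since $W$ commutes with $\Xi$ in every representation, $S_i(t)$ conjugates $b(s_it)$ to $b(t)$. For regular $t$, the operator $J$ becomes the unipotent element $j(t)\in B$ with $b(t)=j(t)tj(t)^{-1}$. The function $y(t)=j(t)f(t)$ is regular on all of $T$.

For $s_i\in W_\lambda$ we have $y(t)=S_i(t)y(s_it)$. The element $j(t)^{-1}S_i(t)j(s_it)\in P$ represents $s_i$ and takes $f(s_it)$ to $f(t)$ in $V'$. So $f$ is $W_\lambda$-equivariant. It therefore extends to an equivariant map $\tilde f$ on the regular semisimple elements of $P$, with $\tilde f(b(t))=y(t)$.

Let $t$ be generic in a component of $\ker\alpha$. Then $b(t)$ is a regular element of $G$. This is clear for simple $\alpha$, and it follows in general because $b(t)$ is conjugate to $b(wt)$. So the $B$-class of $b(t)$ is dense in $t[B,B]$. Thus the map $B\times T\to B$, $(g,t)\mapsto gb(t)g^{-1}$, dominates every divisor along which $\tilde f|_B$ could have a pole. The pullback of $\tilde f$ is regular, so $\tilde f|_B$ is regular. Since $P\times^BB\to P$ is proper and surjective, $\tilde f$ is regular on $P$.

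\emph{Step 2: the filtration of $\cO(P)$.}
Let $Z$ be a finite-dimensional $P$-module with weights of length at most $c$. Embed it in a $B$-module $I$ as in van der Kallen's theorem. Then $Z\subset\Ind_B^PI$. The map $\Ind_B^GI\to\Ind_B^PI$ is onto: on each layer the higher derived inductions vanish, and the map is restriction of sections from $G/B$ to a Schubert variety. So $Z$ is a subquotient of a $G$-module with weights of length at most $c$.

Let $\cO(P)_{\le c}$ be the image of $\cO(G)_{\le c}$. We claim that $\cO(P)_{\le c}/\cO(P)_{<c}$ is dual to $\bigoplus_{|\mu|=c}D_\mu$, where
\[
D_\mu=\sum_{\eta\in W\mu}\langle P\bv_{-\eta}\rangle\otimes\langle P\bv_\eta\rangle\subset\Delta(\mu^*)\otimes\Delta(\mu).
\]
The vector $\bv_{-\eta}\otimes\bv_\eta$ extracts the coefficient of $e^\eta$ in the restriction of a function to $T$. So it and its $P\times P$-translates define functionals on this layer. A function killed by all of them generates a $P$-module with no weight of length $c$. By the previous paragraph, it lies in $\cO(P)_{<c}$. This proves the claim.

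\emph{Step 3: the leading term.}
Take $c$ minimal with $\tilde f\in\cO(P)_{\le c}\otimes V'$. By Step 2, $\tilde f$ gives $P$-maps $D_\mu\to V'$, not all zero, with $\bv_{-\eta}\otimes\bv_\eta\mapsto f_\eta$.

The lines $[\bv_{-\eta}]$ and $[\bv_\eta]$ have opposite parabolic stabilizers containing $T$. So the diagonal $P$-orbit of the pair is dense in the product of Schubert varieties $\overline{P[\bv_{-\eta}]}\times\overline{P[\bv_\eta]}$. Hence the $f_\eta$ with $|\eta|=c$ are not all zero, and they form the leading term of $f$.

Fix $\mu$, and let $X_0$ be the union of these products over $\eta\in W\mu$. The variety $X=G\times^PX_0$ is closed in the product of partial flag varieties
\[
\mathcal F=G[\bv_{\mu^*}]\times G[\bv_\lambda]\times G[\bv_\mu].
\]
Our map $D_\mu\to V'$ gives a $G$-invariant section of $\cO(1,1,1)\otimes V$ on $X$.

The variety $X$ is a union of images of the subvarieties in the splitting theorem. So it is compatibly split in $\mathcal F$ in all large characteristics. As $\cO(1,1,1)$ is ample, its sections on $X$ extend to $\mathcal F$, also in characteristic zero \cite[\S\S1.2 and 1.6]{BK}. By complete reducibility we can choose the extension to be invariant. It is then a $G$-map $\Psi_\mu:\mathcal N_\mu\to V$ with $\Psi_\mu(g_\eta)=f_\eta$. So the leading term of $f$ lies in $\bar L_c$.
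\end{proof}

\section{The equivalence}

\subsection{The structure of $\kappa(V)$}
By \eqref{Si}, the lowest weight vector $\bv_{w_0\lambda}$ is $W$-invariant. Write $\mathbf l_\lambda\in\kappa(\Delta(\lambda))$ for this element.

Filter an admissible bimodule by the maximal length of the degrees of its elements. We say that it has a \emph{flag} if the layer for each length $c$ is a direct sum of reflexive $R_\lambda$-modules, over the dominant $\lambda$ of length $c$.

\begin{Proposition}\label{flag}
Let $V$ have a good filtration. Then $\kappa(V)$ has a flag with pieces $\cY_\lambda(V)$. It is spanned by the elements $\kappa(\phi)\mathbf l_\lambda$, for $\lambda\in\Lambda_+$ and $\phi\in\cH(\Delta(\lambda),V)$.
\end{Proposition}

\begin{proof}
For $\nu\in W\lambda$, write the degree $\nu$ part of $\mathbf l_\lambda$ as $h_\nu J\bv_\nu$. Then $h_{w_0\lambda}=1$. Suppose that $n=\langle\nu,\alpha_i^\vee\rangle>0$. The operator $s_i$ takes the degree $\nu$ part to the degree $s_i\nu$ part. Since $\nu+\alpha_i$ is not a weight, comparing coefficients of $\bv_{s_i\nu}$ in \eqref{Si} gives
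\[
h_{s_i\nu}\doteq s_i(h_\nu)\prod_{j=0}^{n-1}(1-q_i^{2j}e^{\alpha_i}).
\]
By induction along a reduced word,
\[
h_\lambda^{-1}\doteq\prod_{\alpha>0}\ \prod_{0\le j<\langle\lambda,\alpha^\vee\rangle}(1-q_\alpha^{-2j}e^\alpha)=p_\lambda .
\]
Also, $h_\lambda$ is $W_\lambda$-invariant.

Let $y\in\kappa(V)$ have degrees of length at most $c$. By $W$-invariance, its class in the layer is determined by its parts $y_\lambda$ in the dominant degrees of length $c$. A partner of such a $\lambda$ either precedes $\lambda$ or is longer than $c$. So Lemma \ref{block} gives $p_\lambda y_\lambda\in\tk(V)$, and hence $h_\lambda^{-1}y_\lambda\in\cY_\lambda(V)$.

This embeds the layer in $\bigoplus_{|\lambda|=c}\cY_\lambda(V)$. The element $\kappa(\phi)\mathbf l_\lambda$ maps to $\tk(\phi)\bv_\lambda$, so the embedding is onto by Theorem \ref{ext}. Finally, $\cY_\lambda(V)$ is reflexive over $R_\lambda$, being the invariants of a reflexive $R$-module.
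\end{proof}

\begin{Lemma}\label{flagflabby}
An admissible bimodule with a flag is flabby.
\end{Lemma}

\begin{proof}
Let $\cY$ be the piece for $\lambda$. Then $R\otimes_E\cY=(R\otimes_ER_\lambda)\otimes_{R_\lambda}\cY$. The first factor is the torus-equivariant K-theory of a partial flag variety. Its Schubert filtration, ordered by $\prec$, has one layer $R$ in each degree $w\lambda$, on which $R_\lambda$ acts through $w$. These layers are flat over $R_\lambda$. So $M^{[w\lambda]}$ is a twist of $R\otimes_{R_\lambda}\cY$, which is reflexive.
\end{proof}

\subsection{Monoidal structure}

\begin{Proposition}\label{mon}
The functor $\kappa$ is monoidal and fully faithful on $\Tilt$.
\end{Proposition}

\begin{proof}
Let $y'\in\kappa(V')$, and write $y'=\sum_j\kappa(\phi_j)\mathbf l_{\lambda_j}$. By \eqref{cop}, the formula
\[
\theta_{y'}[m]=\sum_j\bigl[(\phi_j)_M(m\odot\bv_{w_0\lambda_j})\bigr]
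\]
defines a map $\VV(M)\to\VV(M\otimes V')$, natural in $M$. For $M=M(x)$ it sends $[\bv_x]$ to $y'(x)$. So it depends only on $y'$ whenever $M$ is a direct sum of Verma modules. This is the case for $M=M(x)\otimes V$ and a dense set of $x$.

On $M(x)\otimes V$, the map is given by the operators $\tk(1_V\otimes\phi_j)$ and powers of $v$. Since $\theta_{zy'}=\theta_{y'}\circ z_M$ for $z\in E$, we obtain an $R$-linear map
\[
\tk(V)\otimes_E\kappa(V')\to\tk(V\otimes V'),\qquad y\otimes y'\mapsto\theta_{y'}(y).
\]
Filter both sides by the weights of $V$, that is, by a Verma flag of $M(x)\otimes V$. On the layer for a basis vector of weight $\nu$, the map is the $\tau_\nu$-twist of the isomorphism $R\otimes_E\kappa(V')\to\tk(V')$. So it is an isomorphism.

Naturality in $M$ shows that it is $W$-equivariant and natural in $V$. The identity $\theta_{\kappa(\phi)y'}=\VV(\phi_M)\theta_{y'}$ shows that it is natural in $V'$, and in particular right $E$-linear. Associativity compares two natural transformations that agree on Verma modules, so it holds too. Taking $W$-invariants gives the monoidal structure.

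Tilting modules have tilting duals. So it suffices to check full faithfulness on maps out of the unit object. Bimodule maps $E\to\kappa(V)$ are the elements of $\cY_0(V)$, and Theorem \ref{ext} applies.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be tilting. Then $\kappa(V)$ is balanced by Lemma \ref{bal}. It is flabby by Proposition \ref{flag} and Lemma \ref{flagflabby}.

By Proposition \ref{mon}, $\kappa(V^*)$ is the monoidal dual of $\kappa(V)$. So $\kappa(V)^\vee$ is $\kappa(V^*)$ with its two actions interchanged. Interchanging the actions turns $R_\lambda$ into $R_{\lambda^*}$, by the isomorphism $w_0\tau_{-\lambda}$, and so it preserves flags. Hence $\kappa(V)^\vee$ is flabby as well.

Together with \eqref{half}, this verifies the hypotheses of Proposition \ref{recog} for $X=\kappa(V)$ and the family of all $K(Y)$. So $\kappa(V)$ is a summand of a sum of $K(Y)$'s, and in particular it is pure. Now apply Proposition \ref{recog} to $X=K(Y)$ and the family of all $\kappa(V)$, using fact (3) of section \ref{s:qg}. The fully faithful monoidal functors $\kappa$ and $K$ thus have the same image after adjoining sums and summands. This is the equivalence.

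If $\lambda$ is minuscule, Proposition \ref{flag} gives $\kappa(\Delta(\lambda))\cong R_\lambda\cong K(\Gr^\lambda)$. Taking tensor products gives $\kappa(V(\ulam))\cong K(\Gr^\ulam)$. The automorphism $X_j$ becomes $\Xi$ on the $j$th factor. At the fixed point with steps $\nu_1,\dots,\nu_m$, it acts by
\[
\tau_{\nu_1+\dots+\nu_{j-1}}(\xi_{\nu_j})=\xi_{\nu_1+\dots+\nu_j}/\xi_{\nu_1+\dots+\nu_{j-1}},
\]
which is the fibre of $\cL_j$.

Finally, tensor all morphism spaces with a commutative $A$-algebra $k$. By \eqref{PW}, the left side becomes the corresponding category for the quantum group over $k$. When $v\mapsto1$, the pavings of the fibre products show that the right side becomes $G$-equivariant K-theory with coefficients in $k$.
\end{proof}

\section{Comparison with the untwisted Grassmannian}

\begin{proof}[Proof of Theorem \ref{decide}]
If $G$ is simply-laced, then $\Gr=Gr$, $\widetilde{G^\vee}=G$ and $E=E^\vee$. Restrict Theorem \ref{main} to the minuscule objects, and specialize to $\C(v)$ and to $v=1$. This gives the two equivalences of Conjecture \ref{conj}.

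Now let $G$ have type $B_n$ or $C_n$, with unique minuscule weight $\lambda$. Extend scalars to $\C$ at $v=1$, or to $\C(v)$; the argument is the same in both cases. Let $T^\vee$ be the maximal torus of $\widetilde{G^\vee}$, with coordinate ring $R^\vee$. The inclusion $E\subset E^\vee$ comes from the isogeny $T^\vee\to T$ under which a root $\alpha$ pulls back to $d_\alpha\alpha^\vee$.

Consider the endomorphism rings in $KConv(Gr)$. For objects of length $0$ and $1$ they are the normal rings $E^\vee$ and $(R^\vee)^{W_\lambda}$. For length $m\ge2$ they are noncommutative. Indeed, after localization they contain matrix algebras whose sizes are the weight multiplicities of $V(\lambda)^{\otimes m}$.

On the algebraic side, Theorem \ref{main} shows that the object $V(\lambda)$ has the commutative endomorphism ring
\[
D=R_\lambda\otimes_EE^\vee .
\]
It remains to show that $D$ is not normal. It is free over $E^\vee$, and by Galois theory the natural finite map $D\to(R^\vee)^{W_\lambda}$ is an isomorphism on generic fibres. So if $D$ were normal, the map
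\[
T^\vee/W_\lambda\longrightarrow T/W_\lambda\times_{T/W}T^\vee/W
\]
would be an isomorphism.

Choose a long root $\alpha$ with $s_\alpha\notin W_\lambda$, and a general point $t\in T^\vee$ with $\alpha^\vee(t)=-1$. Its stabilizer in $W$ is trivial, so $t$ and $s_\alpha t$ are distinct in $T^\vee/W_\lambda$. Its image $\bar t\in T$ satisfies $\alpha(\bar t)=\alpha^\vee(t)^2=1$, so $s_\alpha\bar t=\bar t$. Hence $t$ and $s_\alpha t$ have the same image in the fibre product. Thus $D$ is not normal, and the two categories are not equivalent.
\end{proof}

For $G=Sp_4$ the difference is easy to see. The orbit $Gr^\lambda$ is a three-dimensional quadric, whereas $\Gr^\lambda=\mathbb P^3$. The ring $D$ is generated over $E^\vee$ by the tautological automorphism, and it misses the class of the spinor bundle on the quadric.

\begin{thebibliography}{HLS}
\bibitem[Ba]{Ba} M. Balagovi\'c, Chevalley restriction theorem for vector-valued functions on quantum groups, \emph{Represent. Theory} 15 (2011).
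\bibitem[BW]{BW} H. Bao and W. Wang, Canonical bases arising from quantum symmetric pairs of Kac--Moody type, arXiv:1811.09848.
\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, Equivariant Satake category and Kostant--Whittaker reduction, \emph{Mosc. Math. J.} 8 (2008).
\bibitem[BM]{BM} T. Braden and R. MacPherson, From moment graphs to intersection cohomology, \emph{Math. Ann.} 321 (2001).
\bibitem[BK]{BK} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.
\bibitem[CK]{CK} S. Cautis and J. Kamnitzer, Quantum K-theoretic geometric Satake: the $SL_n$ case, \emph{Compos. Math.} 154 (2018); arXiv:1509.00112.
\bibitem[CG]{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[DK]{DK} I. Dumanski and V. Krylov, Noncommutative resolutions of affine Schubert varieties in type A and canonical bases, arXiv:2606.15981.
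\bibitem[Eb]{Eb} J. N. Eberhardt, K-theory Soergel bimodules, arXiv:2208.01665.
\bibitem[El]{El} B. Elias, Coxeter groups preserving orthants, arXiv:2412.19749.
\bibitem[ET]{ET} B. Elias and K. P. Thomas, Quantum Satake in type A: the general and generic case, arXiv:2609.23253.
\bibitem[Fi]{Fi} P. Fiebig, Sheaves on moment graphs and a generalization of Verma flags, \emph{Adv. Math.} 217 (2008).
\bibitem[GR]{GR} V. Ginzburg and S. Riche, Differential operators on $G/U$ and the affine Grassmannian, \emph{J. Inst. Math. Jussieu} 14 (2015).
\bibitem[HLS]{HLS} M. Harada, G. Landweber and R. Sjamaar, Divided differences and the Weyl character formula in equivariant K-theory, \emph{Math. Res. Lett.} 17 (2010).
\bibitem[Ka]{Ka} M. Kashiwara, The crystal base and Littelmann's refined Demazure character formula, \emph{Duke Math. J.} 71 (1993).
\bibitem[Ku]{Ku} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.
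\bibitem[Lo]{Lo} J. L\"owit, Equivariant K-theory ring of the affine Grassmannian as deformation to normal cone, arXiv:2609.12889.
\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[MR]{MR} C. Mautner and S. Riche, Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture, \emph{J. Eur. Math. Soc.} 20 (2018).
\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings, \emph{Ann. of Math.} 166 (2007).
\bibitem[PR]{PR} G. Pappas and M. Rapoport, Twisted loop groups and their affine flag varieties, \emph{Adv. Math.} 219 (2008).
\bibitem[Ro]{Ro} R. Rouquier, $q$-Schur algebras and complex reflection groups, \emph{Mosc. Math. J.} 8 (2008).
\bibitem[Se]{Se} A. Sevostyanov, Quantum deformation of Whittaker modules and the Toda lattice, \emph{Duke Math. J.} 105 (2000).
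\bibitem[St]{St} R. Steinberg, On a theorem of Pittie, \emph{Topology} 14 (1975).
\bibitem[vK1]{vK1} W. van der Kallen, Longest weight vectors and excellent filtrations, \emph{Math. Z.} 201 (1989).
\bibitem[vK2]{vK2} W. van der Kallen, \emph{Lectures on Frobenius splittings and $B$-modules}, Tata Institute, 1993.
\bibitem[Vu]{Vu} T. Vu, Quantum Harish-Chandra bimodules at roots of unity and affine Hecke category, arXiv:2606.26331.
\end{thebibliography}

\end{document}
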